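\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title[Residual Torsion-Free Nilpotence and Unknotted Surfaces]{Residual Torsion-Free Nilpotence, Bi-Orderability and Unknotted Seifert Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mayland's technique applies to rationally homologically fibered knots with an unknotted minimal genus Seifert surface. It shows that the commutator subgroup of the knot group is residually torsion-free nilpotent under a free factor hypothesis and a prime power hypothesis.
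We replace both hypotheses by a necessary and sufficient topological condition.
For a hyperbolic knot, the condition holds whenever all the minimal genus Seifert surfaces are unknotted.
Hence every rationally homologically fibered knot which is small, Montesinos, alternating or almost alternating has residually torsion-free nilpotent commutator subgroup.
The group of such a knot is bi-orderable when the roots of its Alexander polynomial are real and positive.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout, $J$ is a knot in $S^3$ of genus $g\geq 1$, with exterior $M_J$ and Alexander polynomial $\Delta_J$.
We write $M^\infty$ for the infinite cyclic cover of $M_J$, $t$ for a generator of its deck group, and $G=\pi_1(M^\infty)$ for the commutator subgroup of the knot group.
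The knot is \emph{rationally homologically fibered} if $\deg\Delta_J=2g$.
A Seifert surface is \emph{unknotted} if its complement has free fundamental group.

A group is \emph{residually torsion-free nilpotent} if each nontrivial element survives in some torsion-free nilpotent quotient.
When $G$ has this property, one can apply Gordon's results on ribbon concordance \cite{Gor81} and a criterion for bi-orderability due to Linnell, Rhemtulla and Rolfsen \cite{LRR08}.

The property holds for fibered knots, where $G$ is free, and it fails when $\Delta_J=1$, where $G$ is perfect.
The main tool for other knots has been a technique of Mayland \cite{May75}.
It starts from a rationally homologically fibered knot with an unknotted minimal genus Seifert surface, and it needs two more hypotheses: the surface must satisfy a free factor condition, and the leading coefficient of $\Delta_J$ must be a prime power.
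Mayland and Murasugi \cite{MayMur76} verified the free factor condition for pseudo-alternating knots.
Johnson treated all two-bridge knots by a separate argument \cite{John19}, and applied Mayland's technique to several families of pretzel knots \cite{John20}.
He also found pretzel knots, such as $P(-3,5,5)$, to which the technique cannot apply, and he suggested that its hypotheses may be unnecessary.

We prove the following.

\begin{thm}\label{mainthm}
Let $J$ be a rationally homologically fibered hyperbolic knot.
If every minimal genus Seifert surface of $J$ is unknotted, then $G$ is residually torsion-free nilpotent.
\end{thm}

The hypothesis on Seifert surfaces is known for many classes of knots.
Recall that a knot is \emph{small} if its exterior contains no closed essential surface.

\begin{cor}\label{classcor}
Let $J$ be a rationally homologically fibered knot.
Suppose each prime summand of $J$ is
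\begin{itemize}
\item small,
\item Montesinos,
\item alternating or almost alternating, or
\item hyperbolic and positive.
\end{itemize}
Then $G$ is residually torsion-free nilpotent.
\end{cor}

Alternating knots and positive knots are always rationally homologically fibered \cite{Crom89}, and a genus one knot is so exactly when $\Delta_J\neq1$.
Thus two special cases of Corollary \ref{classcor} are the theorem of Mayland and Murasugi for alternating knots, without the prime power hypothesis, and Johnson's conjecture \cite[Conjecture 1.5]{John20} that a genus one pretzel knot has residually torsion-free nilpotent commutator subgroup if and only if $\Delta_J\neq 1$.

Theorem \ref{mainthm} comes from a complete answer in Mayland's setting.
A \emph{level} is a compact, connected, orientable surface of genus $g$, properly embedded in $M^\infty$, whose boundary is a lift of the longitude.
Two disjoint levels cobound a \emph{slab}.
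A \emph{fold} is a union $P'\cup P$ of two non-product slabs, on opposite sides of a level $S$, such that some homeomorphism of slabs $P'\to P$ is the identity on $S$.

\begin{thm}\label{charthm}
Let $J$ be a rationally homologically fibered knot with an unknotted minimal genus Seifert surface.
\begin{enumerate}[label=(\alph*)]
\item $G$ is residually torsion-free nilpotent if and only if $G$ contains no $\Z^2$ and $M^\infty$ contains no fold.
\item If $J$ is hyperbolic, then $G$ is residually torsion-free nilpotent if and only if $\pi_1(S^3-S)$ is residually torsion-free nilpotent for every minimal genus Seifert surface $S$.
\end{enumerate}
\end{thm}

The proof builds $M^\infty$ one indecomposable slab at a time.
We extend the Fox derivatives of a level to the largest residually torsion-free nilpotent quotient of a union of slabs, with values in Malcev--Neumann series.
The supports of these series show that residual nilpotence can only be lost when the groups on the two sides of the level have too large an intersection in this quotient.
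We then realize that intersection by a fold.
For a hyperbolic knot, we slide the fold into the complement of a Seifert surface.

Several ingredients come from earlier work.
Homology with coefficients in a division ring was used to prove injectivity theorems by Cochran and Harvey \cite{CocHar05}.
The strategy of embedding an amalgam in a completed free group by studying augmentation ideals is due to Jaikin-Zapirain \cite{Jai24}, and for cyclic edge groups we quote a theorem of Jaikin-Zapirain and Morales \cite{JaiMor}.
The cut-and-paste of levels goes back to Kakimizu \cite{Kak92}.
Fox derivatives over division rings also appear in the recent proofs of the parafree conjecture \cite{IIKM,TurIgn}.
Those results describe groups already known to be residually nilpotent, and we do not use them.

\subsection{Possible Generalizations}

Our method has three limitations.
First, it says nothing when $\deg\Delta_J<2g$.
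Second, we do not exhibit a fold for a knot with an unknotted minimal genus Seifert surface, so we do not rule out that one unknotted surface is enough in Theorem \ref{mainthm}.
Third, we need the slabs we attach to have free fundamental group.
Some hypothesis of this kind is necessary: a twisted Whitehead double of a nontrivial knot, with nonzero twisting, is rationally homologically fibered, but its group $G$ contains $\Z^2$.

\begin{quest}
Does Theorem \ref{charthm}(b) hold for all rationally homologically fibered hyperbolic knots?
\end{quest}

\subsection{Application to Bi-Orderability}

A group is \emph{bi-orderable} if it has a total order preserved by multiplication on both sides.
If $G$ is residually torsion-free nilpotent and all roots of $\Delta_J$ are real and positive, then $\pi_1(M_J)$ is bi-orderable; this consequence of \cite{LRR08} is \cite[Theorem B]{CGW15}.
In the other direction, Ito \cite{Ito17} showed that if a rationally homologically fibered knot has bi-orderable group, then $\Delta_J$ has a positive real root.
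A quadratic $Nt^2+(1-2N)t+N$ has two positive roots when $N<0$ and no real roots when $N>0$.
We obtain the following.

\begin{cor}
Let $J$ be as in Theorem \ref{mainthm} or Corollary \ref{classcor}.
\begin{enumerate}
\item If all roots of $\Delta_J$ are real and positive, then $\pi_1(M_J)$ is bi-orderable.
\item If $J$ has genus one and $\Delta_J=Nt^2+(1-2N)t+N$, then $\pi_1(M_J)$ is bi-orderable if and only if $N<0$.
\end{enumerate}
\end{cor}

\subsection{Outline}
Section \ref{secprelim} collects facts about levels and slabs.
Section \ref{secamalgam} contains the algebraic argument.
In section \ref{secfold}, we produce folds and prove Theorem \ref{charthm}(a).
In section \ref{sechyp}, we prove Theorem \ref{charthm}(b), Theorem \ref{mainthm} and Corollary \ref{classcor}.
Appendix \ref{secproofs} proves a lemma about Malcev--Neumann series.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
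\section{Preliminaries on Homology Cylinders}\label{secprelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Set $n=2g$.
A subgroup $A$ of a group $\Gamma$ is \emph{malnormal} if $A\cap xAx^{-1}=1$ for all $x\in\Gamma-A$.

\subsection{Stallings' Theorem}

Let $\Gamma_k$ be the subgroup of elements of $\Gamma$ with a positive power in the $k$th term of the lower central series.
Then $\Gamma$ is residually torsion-free nilpotent exactly when $\bigcap_k\Gamma_k=1$.

\begin{thm}[Stallings \cite{Stal65}]\label{stallings}
Suppose a homomorphism $A\to B$ is an isomorphism on $H_1$ and onto on $H_2$, with coefficients in $\Q$, $\Z$ or $\Z/p$.
For $\Q$, each map $A/A_k\to B/B_k$ is injective.
For $\Z$, the maps on lower central quotients are isomorphisms.
For $\Z/p$, with $A$ and $B$ finitely generated, the map on pro-$p$ completions is an isomorphism.
\end{thm}

\subsection{Cylinders, Levels and Slabs}

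A \emph{cylinder} is a compact, connected, orientable, irreducible 3-manifold $W$ with the following structure.
Its boundary consists of two genus $g$ surfaces with connected boundary, the \emph{ends}, and an annulus joining them, the \emph{side}.
The inclusion of each end is a rational homology equivalence.
By duality, it is enough to check this for one end.

A cylinder is aspherical and collapses to a 2-complex, so $H_2(W;\Z)=0$.
A \emph{level} of $W$ is a properly embedded, connected, orientable surface of genus $g$ bounded by a core of the side.
We count the ends as levels too.
Slabs are defined as before.

\begin{lem}\label{levellem}
Let $W$ be a cylinder.
\begin{enumerate}[label=(\alph*)]
\item Let $f:R\to W$ be a map of a compact, connected, orientable surface which takes $\partial R$ homeomorphically to a core of the side.
Then $R$ has genus at least $g$.
If the genus is $g$, then $f$ is a $\pi_1$-injective rational homology equivalence.
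\item Every slab is a cylinder, and its inclusion is a $\pi_1$-injective rational homology equivalence.
\item If $R$ is a level, then elements of $\pi_1(R)$ which are conjugate in $\pi_1(W)$ are conjugate in $\pi_1(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be the side and $S$ an end.
The pair $(W,V)$ has the rational cohomology of $(S,\partial S)$, so the cup product on $H^1(W,V;\Q)\cong\Q^{n}$ is nondegenerate.
Since $H_2(W)=0$, the surfaces $R$ and $S$ represent the same class in $H_2(W,V)$ up to sign.
So $f^*$ preserves the cup product and is injective.
This gives the homological claims in (a).
Free groups are residually torsion-free nilpotent, so $\pi_1$-injectivity follows from Theorem \ref{stallings}.

A level can be pushed off $S$, which carries $H_1(W;\Q)$, so it separates.
Now (b) follows from (a), Mayer--Vietoris and van Kampen's theorem.

For (c), choose a prime $p$ with $H_*(W,R;\Z/p)=0$.
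By Theorem \ref{stallings}, the two elements are conjugate in every finite $p$-group quotient of $\pi_1(R)$.
In a free group, this implies that they are conjugate \cite[Proposition I.4.8]{LynSch}.
\end{proof}

A cylinder is a product exactly when the inclusion of an end is onto on $\pi_1$ \cite[Theorem 10.2]{Hem76}.
We call it \emph{prime} if it is not a product and each of its levels is parallel to an end.

\begin{lem}\label{corelem}
Let $S$ be an end of a cylinder $W$, and let $F=\pi_1(S)$.
\begin{enumerate}[label=(\alph*)]
\item If $\pi_1(W)$ is free and $W$ is not a product, then finitely many disjoint levels cut $W$ into prime slabs.
\item If $F\leq A\leq\pi_1(W)$ and $A$ is free of rank $n$, then the cover $W_A$ corresponding to $A$ has a compact core which is a cylinder. Its side is the lifted side of $W$, and one of its ends is the lift of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
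If levels cut $W$ into non-product slabs, the slabs between $S$ and these levels give a strictly increasing chain of subgroups containing $F$.
For homological reasons, $F$ lies in no proper free factor of any of them.
By Takahasi's theorem \cite{Tak51}, a free group has only finitely many such subgroups.
So there is a maximal collection of such levels, which proves (a).

For (b), the relative core theorem \cite{McC86} gives an irreducible compact core meeting $\partial W_A$ exactly in the lifts of $S$ and of the side.
It is a handlebody of genus $2g$, so the rest of its boundary has genus $g$.
The map $H_1(F;\Q)\to H_1(A;\Q)$ is injective, hence an isomorphism.
\end{proof}

\begin{lem}\label{rootlem}
Let $P$ be a cylinder whose group contains no $\Z^2$.
Let $S$ be an end, and let $F=\pi_1(S)$.
\begin{enumerate}[label=(\alph*)]
\item If $F$ is malnormal in $\pi_1(P)$, then every incompressible annulus in $P$ with boundary in $S$ is parallel into $S$.
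\item If $P$ is prime and $F$ is not malnormal, then
$\pi_1(P)=F*_{c=z^k}\langle z\rangle$
for some $1\neq c\in F$ and $k\geq2$, and the group of the other end is not malnormal either.
\end{enumerate}
\end{lem}

\begin{proof}
Consider an incompressible annulus with boundary in $S$.
By Lemma \ref{levellem}(c), its boundary curves are isotopic in $S$ as oriented curves, so they cobound an annulus in $S$.
The two annuli form a torus.
This torus is compressible and does not lie in a ball, so it bounds a solid torus, around which each annulus winds $k\geq1$ times.
If $k=1$, the annuli are parallel.
If $k\geq2$, the core $z$ lies outside $F$ and commutes with $z^k\in F$, so $F$ is not malnormal.
This proves (a).

If $F$ is not malnormal, the annulus theorem \cite[VIII.13]{Jaco80} gives such an annulus with $k\geq2$.
A neighborhood of the union of $S$ and the solid torus is a non-product slab.
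As $P$ is prime, this slab is $P$ up to a collar.
It has the same description from its other end, and (b) follows.
\end{proof}

So a prime cylinder without $\Z^2$ either has both end groups malnormal or neither.
In the first case we say that it has \emph{malnormal ends}.

\subsection{The Infinite Cyclic Cover}

From now on, $J$ is rationally homologically fibered.
We think of $t$ as moving $M^\infty$ upward, and we write $[S,S']$ for the slab with bottom $S$ and top $S'$.

If $S$ is a lift of a minimal genus Seifert surface, then $[S,tS]$ is $M_J$ cut along that surface.
It is a cylinder because the Seifert matrix is nonsingular.
The cylinders $[t^{-i}S,t^iS]$ exhaust $M^\infty$, so Lemma \ref{levellem} applies to $M^\infty$ as well.

A group is \emph{parafree} if it is residually nilpotent and has the lower central quotients of a free group.

\begin{lem}\label{coverlem}
\begin{enumerate}[label=(\alph*)]
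\item $G$ is residually torsion-free nilpotent if and only if the group of every slab is.
\item If $W\subset M^\infty$ is a slab, then $H_1(W;\Z)$ is torsion-free, and $\pi_1(W)$ is residually torsion-free nilpotent if and only if it is parafree.
\item The group of a fold is not residually torsion-free nilpotent.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from Theorem \ref{stallings}, since $G$ is the union of the groups of slabs.

If $W\subset W'$ are slabs, then $H_2(W',W;\Z)$ is free abelian of rank zero.
So $H_1(W;\Z)$ embeds in $H_1(M^\infty;\Z)$, which is torsion-free \cite{Crow63}.
By Theorem \ref{stallings}, $\pi_1(W)$ has the lower central quotients of a free group.
These are torsion-free, which gives (b).

The group of a fold is a double $A*_FA$ with $F\neq A$.
The retraction to $A$ is a rational homology equivalence with nontrivial kernel.
By Theorem \ref{stallings}, this kernel lies in $(A*_FA)_k$ for all $k$.
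\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Amalgams and Supports of Fox Derivatives}\label{secamalgam}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, $W$ is a cylinder, $S$ is a level, and $F=\pi_1(S)$ has basis $f_1,\ldots,f_n$.
Put
\[
\Pi=\pi_1(W)\qquad\text{and}\qquad\Gamma=\Pi\Big/\bigcap_k\Pi_k .
\]
By Theorem \ref{stallings}, $F$ embeds in $\Gamma$, and so does the group of any slab if that group is residually torsion-free nilpotent.
We write $I_A$ for the augmentation ideal of a group algebra $\Q A$.
The kernel of $\Q\Gamma\to\Q[\Gamma/A]$ is $\Q\Gamma\, I_A$.

\subsection{Extending the Fox Derivatives}

Order each quotient $\Gamma_k/\Gamma_{k+1}$, and give $\Gamma$ the resulting lexicographic bi-order.
The formal sums of elements of $\Gamma$ with rational coefficients and well-ordered support form the Malcev--Neumann division ring $\Q((\Gamma))$ \cite{Neu49}.

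Let $\D^{(k)}$ be the subring of series whose support meets each coset of $\Gamma_k$ in a finite set.
Summing over cosets gives a ring homomorphism
\[
\rho_k:\D^{(k)}\to\Q((\Gamma/\Gamma_k)).
\]
Let $\D$ be the increasing union of the rings $\D^{(k)}$.
The next lemma is essentially due to Eizenbud and Lichtman \cite{EizLic87}; a proof is in the appendix.

\begin{lem}\label{ringlem}
The ring $\D$ is a division ring.
If $0\neq d\in\D$, then $\rho_k(d)\neq0$ for all large $k$.
A square matrix over $\Q\Gamma$ whose augmentation is invertible is invertible over $\D$.
\end{lem}

For a subgroup $U\leq\Gamma$, the elements of $\D$ supported in $U$ form a division subring $\D(U)$.
A \emph{derivation} is a map with $\partial(xy)=\partial x+x\,\partial y$.
Let $e_1,\ldots,e_n$ be the standard row vectors, and let $\mathbf f$ be the column with entries $f_i-1$.

\begin{lem}\label{derlem}
There is a derivation $\partial:\Gamma\to\D^n$ with $\partial f_i=e_i$ and the following properties.
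\begin{enumerate}[label=(\alph*)]
\item $x-1=(\partial x)\mathbf f$ for all $x\in\Gamma$.
\item If $U\leq \Gamma$ is the image of the group of a slab with end $S$, then $\partial U\subset\D(U)^n$.
\end{enumerate}
\end{lem}

\begin{proof}
The pair $(W,S)$ is homotopy equivalent to a relative 2-complex with no rational homology.
So $\Pi$ has a presentation
\[
\langle f_1,\ldots,f_n,u_1,\ldots,u_m\mid r_1,\ldots,r_m\rangle
\]
whose Fox matrix $(B\ \ C)$, taken over $\Q\Gamma$, has a square block $C$ with invertible augmentation.
Derivations $\Pi\to\D$ correspond to columns of values on the generators which are annihilated by $(B\ \ C)$.
Since $C$ is invertible over $\D$, any values on the $f_i$ extend uniquely to a derivation.
This defines $\partial$ on $\Pi$.

Both sides of (a) are derivations agreeing on the $f_i$, so they are equal.
For (b), repeat the construction for the slab.
Its Fox matrix has entries in $\Q U$, so the resulting derivation takes values in $\D(U)^n$.
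By uniqueness it is the restriction of $\partial$.

It remains to show that $\partial x=0$ when $x\in\Pi$ is trivial in $\Gamma$.
Take $k$ so large that all entries of the $\partial u_j$ lie in $\D^{(k)}$, and put $N=\Gamma/\Gamma_k$.
The derivation $\rho_k\partial$ takes values in a finitely generated torsion-free $\Q N$-module.
As $\Q N$ is a Noetherian domain, this module embeds in a free module $L$.
So $\rho_k\partial$ is the first coordinate of a homomorphism $\Pi\to L\rtimes N$.

By Jennings' theorem \cite{Jen55}, $\bigcap_l I_N^l=0$.
Thus the torsion-free nilpotent groups $(L/I_N^lL)\rtimes N$ separate the points of $L\rtimes N$, and $\rho_k\partial x=0$.
This holds for all large $k$, so $\partial x=0$.
\end{proof}

We extend $\partial$ linearly to $\Q\Gamma$.
Its restriction to $I_\Gamma$ is a map of left $\Q\Gamma$-modules, and $r=(\partial r)\mathbf f$ for $r\in I_\Gamma$.

If $A$ is a free group with basis $\{a_j\}$, the Fox derivatives give an isomorphism of left modules $\partial_A:I_A\to\bigoplus_j\Q A$.
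We abbreviate $\partial_A(x-1)$ to $\partial_Ax$.
Suppose that $A$ has rank $n$ and $F\leq A\leq\Gamma$.
Let $T_A$ be the square matrix with rows $\partial_Af_i$, and let $Y$ be the square matrix with rows $\partial a_j$.
The chain rule gives $\partial x=(\partial_Ax)Y$ for $x\in A$.
Taking $x=f_i$ shows that $Y=T_A^{-1}$, so
\begin{equation}\label{chain}
(\partial x)\,T_A=\partial_Ax\qquad\text{for }x\in A.
\end{equation}

\begin{lem}\label{conjlem}
Let $A$ be free of rank $n$ with $F\leq A\leq\Gamma$.
If $x\in\Gamma-A$, then $A\cap xAx^{-1}$ is trivial or infinite cyclic.
\end{lem}

\begin{proof}
Put $\delta y=(\partial y)T_A$.
This is a derivation on $\Gamma$, and by (\ref{chain}) its values on $A$ have finite support.
If $e=xe'x^{-1}$ with $e,e'\in A-\{1\}$, then
\[
(1-e)\,\delta x=\delta e-x\,\delta e'
\]
has finite support.
So the coefficients of $\delta x$ are constant on all but finitely many cosets $\langle e\rangle y$.
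These constants are zero because the support is well-ordered.

If $A\cap xAx^{-1}$ is not cyclic, we can apply this to two elements $e_1$ and $e_2$ which generate a free group of rank two.
A coset of $\langle e_1\rangle$ meets a coset of $\langle e_2\rangle$ in at most one point, so $\delta x$ has finite support.
Let $\mathbf a$ be the column with entries $a_j-1$.
Then $\mathbf f=T_A\mathbf a$, and $x-1=(\delta x)\mathbf a$ lies in $\Q\Gamma\,I_A$.
Hence $x\in A$, a contradiction.
\end{proof}

\subsection{When an Amalgam Is Residually Torsion-Free Nilpotent}

The following proposition takes the place of Mayland's two hypotheses.

\begin{prop}\label{amalgamprop}
Suppose $S$ cuts $W$ into two slabs with groups $U$ and $X$, where $U$ is residually torsion-free nilpotent and $X$ is free.
Let $A=U\cap X$, the intersection being taken in $\Gamma$.
\begin{enumerate}[label=(\alph*)]
\item $A$ is free of rank $n$.
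\item If $A=F$ and $F$ is malnormal in $X$, then $\Pi=U*_FX$ is residually torsion-free nilpotent.
\end{enumerate}
\end{prop}

\begin{proof}
The group $X$ has rank $n$.
Let $x_1,\ldots,x_n$ be a basis, and write $T=T_X$.
For a subgroup $E\leq X$, choose representatives $s$ of the cosets $Es$, with $1$ among them.
The linear map sending $es$ to $e$ restricts to a retraction of left $\Q E$-modules
\[
\theta_E:I_X\to I_E .
\]

(a) The group $A$ is free.
Its rank is at least $n$, because $H_1(F;\Q)\to H_1(X;\Q)$ is injective and factors through $H_1(A;\Q)$.
Consider the maps of left $\D(A)$-vector spaces
\[
\D(A)\otimes_{\Q A}I_A\longrightarrow\D(A)\otimes_{\Q A}I_X\cong\D(A)\otimes_{\Q A}(\Q X)^n\longrightarrow\D^n ,
\]
where the isomorphism is given by $\partial_X$.
The first map is injective because of $\theta_A$.
The last is injective because distinct cosets $As$ are disjoint.

By (\ref{chain}), the image is spanned by the vectors $(\partial a)T$ with $a\in A$.
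By Lemma \ref{derlem}(b), the entries of $\partial a$ lie in $\D(U)\cap\D(X)=\D(A)$.
So the image has dimension at most $n$.
The dimension of the source is the rank of $A$.

(b) The kernel of $\Pi\to\Gamma$ acts freely on the Bass--Serre tree.
So it is the fundamental group of the quotient graph, whose edge set is $\Gamma/F$ and whose vertex set is $\Gamma/U\sqcup\Gamma/X$.
A rational 1-cycle in this graph is represented by an element
\[
r\in\Q\Gamma\,I_U\cap\Q\Gamma\,I_X .
\]
We will show that $r\in\Q\Gamma\,I_F$.
Then the graph is a tree, and $\Pi=\Gamma$.

Let $v=\partial r$.
By Lemma \ref{derlem}(b), $v$ is supported on finitely many cosets $yU$, and also on finitely many cosets $yX$.
Since $U\cap X=F$, it is supported on finitely many cosets $yF$.
Since $r\in\Q\Gamma\,I_X$, equation (\ref{chain}) shows that $vT$ has finite support.

Write $T=\sum_sT_ss$, a finite sum over representatives of the cosets $Fs$ in $X$, where each $T_s$ is a matrix over $\Q F$.
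The term $vT_ss$ is supported on finitely many sets $yFs$.
If $s\neq s'$ and $w,w'\in yFs\cap y'Fs'$, then
\[
w^{-1}w'\in s^{-1}Fs\cap s'^{-1}Fs'=1
\]
by malnormality.
So different terms of $vT=\sum_s vT_ss$ overlap in finite sets.
It follows that each $vT_s$ has finite support.

Finally, apply the $\Q F$-linear map $\partial_F\theta_F$ to the identities
\[
f_i-1=\sum_{s,j}(T_s)_{ij}\,s(x_j-1).
\]
This shows that $\sum_sT_sB_s$ is the identity matrix, where $B_s$ is the matrix over $\Q F$ with rows $\partial_F\theta_F(s(x_j-1))$.
Therefore $v=\sum_s(vT_s)B_s$ has finite support, and $r=v\mathbf f\in\Q\Gamma\,I_F$.
\end{proof}

When the new slab adjoins a root, we use the following result instead.

\begin{thm}[Jaikin-Zapirain and Morales \cite{JaiMor}]\label{jmthm}
Let $U$ and $V$ be finitely generated parafree groups, with nontrivial elements $u\in U$ and $v\in V$.
Suppose that $uv^{-1}$ is not a proper power in the abelianization of $U*V$, and that $u$ is not a proper power in $U$.
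Then $U*_{u=v}V$ is parafree.
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Folds}\label{secfold}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Realizing Subgroups by Slabs}

We recall what we need from the theory of least area surfaces of Freedman, Hass and Scott \cite[Sections 5--7]{FHS83}.
Let $f:R\to W$ be a proper map of a genus $g$ surface as in Lemma \ref{levellem}(a), and let $H=f_*\pi_1(R)$.
After a homotopy rel boundary, $f$ lifts to an embedding in the cover corresponding to $H$.
Its preimage $\widetilde R$ separates the universal cover $\widetilde W$.

A translate $x\widetilde R$ \emph{crosses} $\widetilde R$ if it has points on both sides of $\widetilde R$ which are arbitrarily far from $\widetilde R$.
For a least area map, distinct translates meet only if they cross.
Every point of $x\widetilde R$ is a bounded distance from the boundary of $x\widetilde R$, so we have the following criterion.

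\begin{thm}[Freedman--Hass--Scott]\label{fhs}
Suppose that for each $x\in\pi_1(W)-H$, the boundary of $x\widetilde R$ lies on one side of $\widetilde R$.
Then $f$ is homotopic rel boundary to an embedding.
\end{thm}

Note that distinct translates share no boundary line, because $f$ embeds $\partial R$.

\begin{lem}\label{embedlem}
Let $C$ and $W$ be cylinders with a common end $S$, and let $R$ be the other end of $C$.
Suppose that $A=\pi_1(C)$ is free, that $H=\pi_1(R)$ is malnormal in $A$, and that $\pi_1(W)$ is residually torsion-free nilpotent.
Then every injection $A\to\pi_1(W)$ which is the identity on $\pi_1(S)$ is induced by a homeomorphism from $C$ to a slab of $W$ which is the identity on $S$.
\end{lem}

\begin{proof}
Regard $A$ as a subgroup of $\pi_1(W)$.
Realize the inclusion by a map $f:C\to W$ which is the identity on $S$ and embeds the side of $C$ in the side of $W$.

It is enough to homotope $f|_R$ rel boundary to an embedding.
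Indeed, $f$ then takes $\partial C$ homeomorphically to the boundary of a slab $C'$.
The manifold $C$ is a handlebody, and the images of its meridians are null-homotopic in $W$, hence in $C'$.
By Dehn's lemma and irreducibility, the boundary map extends to a homeomorphism $C\to C'$.
It induces the given injection because $\pi_1(\partial C)$ surjects onto $A$.

First, we apply this with $W$ replaced by the core of $W_A$ from Lemma \ref{corelem}(b).
For $x\in A-H$, we have $H\cap xHx^{-1}=1$.
So $x\widetilde R\cap\widetilde R$ is compact, and it lies in a disk in the interior of $x\widetilde R$.
The complement of this disk is connected and contains the boundary of $x\widetilde R$.
By Theorem \ref{fhs}, we may therefore assume that $C$ is embedded in $W_A$ as a core.

Next, we check the criterion in $W$ itself.
Let $\widetilde C$ be the preimage of this core in $\widetilde W$.
The components of $\widetilde W-\widetilde C$ correspond to the disjoint frontier surfaces $a\widetilde R$, that is, to the cosets in $A/H$.
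In particular, the criterion holds for $x\in A-H$.

Let $x\notin A$, and put $E=A\cap xHx^{-1}$.
By Lemma \ref{conjlem}, $E$ is trivial or infinite cyclic.
The set $x\widetilde R\cap\widetilde C$ is compact modulo $E$.
It misses the boundary of $x\widetilde R$, because the only lifts of $\partial R$ which meet $\widetilde C$ are the boundary lines of the surfaces $a\widetilde R$.

If $E$ is trivial, this set lies in a disk in the interior of $x\widetilde R$.
So the boundary of $x\widetilde R$ lies in one component of $\widetilde W-\widetilde C$.

If $E$ is infinite cyclic, the set lies in an $E$-invariant strip in the interior of $x\widetilde R$.
The complement of the strip has two components, and each lies in an $E$-invariant component of $\widetilde W-\widetilde C$.
By malnormality, $E$ fixes at most one coset in $A/H$.
So again the boundary of $x\widetilde R$ lies in one component of $\widetilde W-\widetilde C$.

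In both cases the boundary lies on one side of $\widetilde R$, and Theorem \ref{fhs} applies.
\end{proof}

\begin{prop}\label{foldprop}
Suppose $G$ contains no $\Z^2$.
Let $W=W_0\cup_SP$ be a slab in $M^\infty$, where $P$ is prime with free fundamental group.
Suppose that $\pi_1(W_0)$ is residually torsion-free nilpotent and $\pi_1(W)$ is not.
Then $P$ has malnormal ends, and $W_0$ contains a slab $P'$ such that $P'\cup P$ is a fold along $S$.
\end{prop}

\begin{proof}
Put $F=\pi_1(S)$, $U=\pi_1(W_0)$ and $X=\pi_1(P)$.

Suppose $F$ is not malnormal in $X$.
By Lemma \ref{rootlem}, $\pi_1(W)=U*_{c=z^k}\langle z\rangle$ with $k\geq2$.
If $c$ were a proper power of some $y\in U$, then $c$ and $yz$ would generate $\Z^2$.
So $c$ is not a proper power in $U$.
By Lemma \ref{coverlem}(b), $U$ is parafree and $H_1(W;\Z)$ is torsion-free.
The latter shows that $cz^{-k}$ is not a proper power in the abelianization of $U*\langle z\rangle$.
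By Theorem \ref{jmthm}, $\pi_1(W)$ is parafree, which contradicts our assumption.
Hence $P$ has malnormal ends.

By Proposition \ref{amalgamprop}, there is a free group $A\neq F$ of rank $n$ which contains $F$ and embeds in both $U$ and $X$ by maps fixing $F$.
By Lemma \ref{corelem}, the cover of $P$ corresponding to $A$ contains a prime cylinder $C$ with end $S$.
Since $\pi_1(C)\leq X$, the group $F$ is malnormal in $\pi_1(C)$.
So $C$ has malnormal ends, by Lemma \ref{rootlem}.

By Lemma \ref{embedlem}, $C$ embeds as a slab in $P$ and as a slab $P'$ in $W_0$, in each case by a map fixing $S$.
As $P$ is prime, the first slab is $P$ up to a collar.
Therefore $P'\cup P$ is a fold.
\end{proof}

\subsection{Proof of Theorem \ref{charthm}(a)}

A \emph{stack} of period $m\geq1$ is an increasing sequence of disjoint levels $S_i$, for $i\in\Z$, such that $tS_i=S_{i+m}$ and each slab $P_i=[S_{i-1},S_i]$ is prime with free fundamental group.
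Each $S_i$ projects to a minimal genus Seifert surface, whose complement has fundamental group $\pi_1([S_i,S_{i+m}])$.
By Lemma \ref{corelem}(a), a non-fibered knot with an unknotted minimal genus Seifert surface has a stack.

\begin{proof}[Proof of Theorem \ref{charthm}(a)]
Suppose $G$ is residually torsion-free nilpotent.
By Lemma \ref{coverlem}, there is no fold, and the group of every slab is parafree.
Two-generator subgroups of parafree groups are free \cite[Theorem 4.2]{Baum69}, so $G$ contains no $\Z^2$.

Conversely, suppose there is no $\Z^2$ and no fold.
If $J$ is fibered, then $G$ is free.
Otherwise, choose a stack.
By Proposition \ref{foldprop} and induction on $b-a$, every slab $[S_a,S_b]$ has residually torsion-free nilpotent group.
These slabs exhaust $M^\infty$, so Lemma \ref{coverlem}(a) finishes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
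\section{Hyperbolic Knots}\label{sechyp}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Until the proof of Corollary \ref{classcor}, $J$ is hyperbolic.
Every $\Z^2$ in the knot group is then peripheral, so $G$ contains none.
Also, the longitude $\lambda$ is not a proper power.

The two halves of a fold may be spread over many fundamental domains.
We will slide them together, and then exclude the case where one half is a translate of the other.

\subsection{Sliding a Fold}

Let $P$ be a prime slab with malnormal ends $S$ and $R$.
Apply the characteristic pair theorem \cite[Chapter V]{JacSha79} to $(P,S\cup R)$.
No essential annulus has both boundary curves in the same end.
So the characteristic pair is a product $\Phi\times I$ joining a subsurface $\Phi\subset S$ to a subsurface of $R$.
An essential loop in one end is freely homotopic into the other end exactly when it is homotopic, in its own end, into the copy of $\Phi$ there.

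Let $\B(P)$ be the set of free homotopy classes in $M^\infty$ of the boundary curves of $\Phi$ which are not peripheral in $S$, taken with both orientations.
This set is finite, and it is the same whichever end is used.
The curves defining it are the non-peripheral simple closed curves in $\Phi$ which can be homotoped off every loop in $\Phi$.
So they are respected by homeomorphisms of slabs.

\begin{lem}\label{periodiclem}
If $\B(P)$ is nonempty, then it is not invariant under any nonzero power of $t$.
\end{lem}

\begin{proof}
Otherwise, a nonzero power of $t$ fixes the class of a non-peripheral curve $c\subset S$.
Then $c$ commutes with an element of $\pi_1(M_J)-G$, and the two generate a peripheral $\Z^2$.
So $c$ is conjugate in $\pi_1(M_J)$ to a power of $\lambda$.
The meridian commutes with $\lambda$, so the conjugating element can be taken in $G$.
By Lemma \ref{levellem}(c), $c$ is peripheral in $S$, a contradiction.
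\end{proof}

\begin{lem}\label{slidelem}
Let $P$ be a prime slab with malnormal ends and bottom $S$.
Let $Q\subset W_0$ be non-product slabs with top $S$, and let $S_Q$ be the bottom of $Q$.
Suppose that $W_0$ contains a slab which forms a fold with $P$, and that $Q$ does not.
Then the following hold.
\begin{enumerate}[label=(\alph*)]
\item Some level $S^*$ cuts $Q\cup P$ into a lower slab $P^*\cong P$ and an upper slab $Q^*\cong Q$.
\item Some slab $P''\subset W_0$ with top $S_Q$ forms a fold with $P^*$.
\item $\B(P'')=\B(P)$, and this set is nonempty.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $P'=[S',S]\subset W_0$ forming a fold with $P$, with $S'$ transverse to $S_Q$ and $\partial S'$ disjoint from $\partial S_Q$.
Do this so that $S'\cap S_Q$ has as few curves as possible.
These curves are essential in both surfaces, by incompressibility and irreducibility.
No component of $S_Q\cap P'$ is an annulus with both boundary curves on $S'$.
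Indeed, such an annulus is parallel into $S'$ by Lemma \ref{rootlem}(a), and an isotopy of $S'$ would reduce the number of curves.
\medskip

\noindent\textit{The intersection $Q\cap P'$ is a product.}
Put
\[
\Sigma=S_Q\cap P',\qquad \Sigma^c=S'\cap Q,\qquad S^\vee=\Sigma\cup\Sigma^c .
\]
Then $S^\vee$ is the bottom of $Q\cap P'$.
The remaining pieces of $S_Q$ and $S'$ form the bottom $S^\wedge$ of $Q\cup P'$.
Each of $S^\vee$ and $S^\wedge$ is orientable, has one boundary circle, and has no sphere component.
By Lemma \ref{levellem}(a), the component with boundary has genus at least $g$ in each case.
Since
\[
\chi(S^\vee)+\chi(S^\wedge)=2\chi(S),
\]
these components have genus $g$ and all the others are tori.
A torus in $S^\vee$ would contain an annulus of the kind we excluded.
So $S^\vee$ is a level.

As $P'$ is prime, $S^\vee$ is parallel to $S'$ or to $S$.
In the first case, $Q\cap P'$ would form a fold with $P$, contrary to hypothesis.
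So $Q\cap P'\cong S\times I$.
We use this product to regard $\Sigma$ and $\Sigma^c$ as complementary subsurfaces of $S$.
\medskip

\noindent\textit{The slabs can be exchanged.}
Let $B'$ and $B_Q$ be the closures of $P'-Q$ and $Q-P'$.
Then
\[
P'=(S\times I)\cup_\Sigma B',\qquad Q=(S\times I)\cup_{\Sigma^c}B_Q,\qquad P=(S\times I)\cup_\Sigma B,
\]
where $B$ is the mirror copy of $B'$ given by the fold.

By excision, $H_*(B_Q,\Sigma^c;\Q)=0$.
By duality, the same holds with $\Sigma^c$ replaced by the bottom of $B_Q$.
So each component of $B_Q$ has a connected top and a connected bottom, with the same Euler characteristic and with matching boundary curves.
Hence the bottom of $B_Q$ is homeomorphic to $\Sigma^c$ rel boundary.
In other words, there is a homeomorphism $S\to S_Q$ which is the identity on $\Sigma$.
In the same way, there is a homeomorphism from $S$ to the top of $P$ which is the identity on $\Sigma^c$.

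Inside $Q\cup P$, the parts $B$ and $B_Q$ lie over complementary subsurfaces.
So we can slide $B$ down along $\Sigma\times I$ and $B_Q$ up along $\Sigma^c\times I$.
This cuts $Q\cup P$ into a lower piece
\[
P^*=(S_Q\times I)\cup_\Sigma B
\]
and an upper piece $Q^*$, consisting of $B_Q$ attached along $\Sigma^c$ to a collar of the top of $P$.
The homeomorphisms just found give $P^*\cong P$ and $Q^*\cong Q$, which proves (a).

Let $P''$ be a regular neighborhood of $S_Q\cup B'$ in the part of $W_0$ below $S_Q$.
Then $P''=(S_Q\times I)\cup_\Sigma B'$, so $P''\cup P^*$ is a fold.
This proves (b).
\medskip

\noindent\textit{The curves are unchanged.}
Every loop in $\Sigma^c$ is homotopic into the subsurface $\Phi$ associated with $P$.
So the curves defining $\B(P)$ can be homotoped off every loop in $\Sigma^c$, and they are therefore isotopic into $\Sigma$.
We have constructed a homeomorphism $P\to P''$ which moves $\Sigma$ along the product $\Sigma\times I$.
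Hence $\B(P'')=\B(P)$.

Some curve of $\Sigma\cap\Sigma^c$ is not peripheral.
If not, one of $\Sigma$ and $\Sigma^c$ is a possibly empty union of peripheral annuli.
The corresponding $B'$ or $B_Q$ is then a union of solid tori.
The annuli are longitudinal because $\lambda$ is not a proper power, so $P'$ or $Q$ is a product, which is false.

Thus $\Phi$ carries a non-peripheral curve.
It does not carry all of $\pi_1(S)$, since $P$ is not a product.
So $\Phi$ has a non-peripheral boundary curve, which proves (c).
\end{proof}

\subsection{Excluding a Reflection}

An \emph{orbi-lens space} is the quotient of $S^3$ by a finite cyclic subgroup of $SO(4)$.
A knot in it is \emph{primitive} if it generates the orbifold's first homology.

\begin{thm}[{Boileau--Boyer--Cebanu--Walsh \cite[Theorem 1.5]{BBCW12}}]\label{bbcw}
If a primitive knot in an orbi-lens space has a nontrivial surgery which is an orbi-lens space, then its exterior fibers over the circle with 2-orbifold fibers.
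\end{thm}

\begin{lem}\label{reflectlem}
Let $S$ be a lift of a minimal genus Seifert surface, and let $P=[S,tS]$.
Then $t^{-1}P$ and $P$ do not form a fold.
\end{lem}

\begin{proof}
Suppose they do.
Then $P$ is not a product, so $J$ is not fibered.
Let $h:P\to t^{-1}P$ be a homeomorphism fixing $S$ pointwise.
Then $\sigma=th$ is a homeomorphism of $P$ which exchanges the ends and agrees with $t$ on $S$.
Define $\phi$ and $r$ on $t^iP$ by
\[
\phi=t^i\sigma^2t^{-i}\qquad\text{and}\qquad r=t^{-i-1}\sigma^{2i+1}t^{-i}.
\]
Since $\sigma^2$ preserves $S$ and $\sigma|_S=t|_S$, the formulas agree on the levels $t^iS$.
They define homeomorphisms of $M^\infty$ with
\[
\phi t=t\phi,\qquad r\phi=\phi r,\qquad rtr^{-1}=t^{-1}\phi,\qquad r|_S=\mathrm{id}.
\]

The map $\phi$ descends to an orientation-preserving homeomorphism of $M_J$ which fixes the class of $\lambda$.
By Mostow--Prasad rigidity, it is homotopic to an isometry of $S^3-J$.
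This isometry generates a finite cyclic group $Z$, acting on the cusp by translations.
Let $\Lambda\leq PSL_2(\mathbb C)$ be the fundamental group of the orbifold $(S^3-J)/Z$.

The group $\Lambda$ acts faithfully on $G$ by conjugation.
Its image in $\mathrm{Aut}(G)$ is the preimage of the subgroup $\langle t,\phi\rangle$ of $\mathrm{Out}(G)$.
So the automorphism $r_*$ of $G$ normalizes $\Lambda$.
By rigidity again, $r_*$ is induced by an isometry $\hat r$ of $\mathbb H^3$ normalizing $\Lambda$.
This isometry centralizes the non-elementary group $\pi_1(S)$.
It is not the identity, because it takes $\pi_1(P)$ to $\pi_1(t^{-1}P)$.
So $\hat r$ is a reflection.

By the Smith conjecture and the geometrization of finite group actions, $Z$ extends to an action on $S^3$ which is free on $J$ and conjugate to an orthogonal action; see \cite{BBCW12}.
Thus $S^3/Z$ is an orbi-lens space.
The image of $J$ is primitive because its preimage is connected.
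Its meridian is the image of the meridian $\mu$ of $J$, and $\pi_1(M_J)$ is the normal closure of $\mu$ in $\Lambda$.

If $\hat r$ moves the slope of $\mu$, then filling along the new slope gives a nontrivial orbi-lens space surgery.
By Theorem \ref{bbcw}, $M_J/Z$ fibers over the circle.
So does $M_J$, a contradiction.

If $\hat r$ preserves the slope of $\mu$, then it conjugates $\mu$ to $\mu^{-1}$, since it is a reflection fixing $\lambda$.
But $r_*$ acts trivially on $H_1(G;\Q)\cong H_1(S;\Q)$.
So $t=t^{-1}$ on this nonzero vector space, and $\Delta_J$ vanishes at $1$ or $-1$.
This is impossible for a knot.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}

\begin{proof}[Proof of Theorem \ref{charthm}(b)]
The complement group of every minimal genus Seifert surface embeds in $G$, which gives one direction.

Conversely, suppose that all these groups are residually torsion-free nilpotent and $G$ is not.
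Then $J$ is not fibered.
Among all stacks, choose one with a slab $[S_a,S_b]$ whose group is not residually torsion-free nilpotent, and with $b-a$ as small as possible.
Let $m$ be the period.
By hypothesis, $b-a>m$.

By minimality and Proposition \ref{foldprop}, $P_b$ has malnormal ends, and $W_0=[S_a,S_{b-1}]$ contains a slab forming a fold with $P_b$.
\medskip

\noindent\textit{Case $b-a=2$.}
Here $m=1$, so $W_0=t^{-1}P_b$.
As $W_0$ is prime, it forms a fold with $P_b$ itself.
This contradicts Lemma \ref{reflectlem}.
\medskip

In the remaining cases, $b-a\geq3$.
By minimality and Lemma \ref{coverlem}(c), no slab in $[S_{a+1},S_{b-1}]$ forms a fold with $P_b$.
\medskip

\noindent\textit{Case $b-a\geq 3$ and $b-a\equiv1\pmod m$.}
Here $P_b=t^kP_{a+1}$ for some $k>0$.
Apply Lemma \ref{slidelem} with $P=P_b$ and $Q=[S_{a+1},S_{b-1}]$.
The slab $P''$ lies in the prime slab $P_{a+1}$, so the two agree up to a collar.
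Hence
\[
\B(P_{a+1})=\B(P_b)=t^k\B(P_{a+1})\neq\emptyset .
\]
This contradicts Lemma \ref{periodiclem}.
\medskip

\noindent\textit{Case $b-a\geq 3$ and $b-a\not\equiv1\pmod m$.}
Here $m\geq2$, so the translates of $P_{b-1}\cup P_b$ have disjoint interiors.
Apply Lemma \ref{slidelem} with $P=P_b$ and $Q=P_{b-1}$.
Replace $S_{b-1}$ and its translates by $S^*$ and its translates.
By part (a) of that lemma, the result is a stack.
The level $S_a$ is unchanged, because it is not a translate of $S_{b-1}$.
The slab $[S_a,S^*]$ consists of $b-a-1$ prime pieces and contains the fold $P''\cup P^*$.
This contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Free groups are residually torsion-free nilpotent, so Theorem \ref{charthm}(b) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classcor}]
The prime summands of $J$ are rationally homologically fibered, and $G$ is the free product of their commutator subgroups.
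Free products preserve residual torsion-free nilpotence \cite{Mal49}.
So we may assume that $J$ is prime.

Then $J$ is a torus knot or is hyperbolic.
This follows from Thurston's theorem for small knots, and from \cite{Oer84}, \cite{Men84} and \cite{Ada92} for Montesinos, alternating and almost alternating knots.
Torus knots are fibered, so assume that $J$ is hyperbolic.

Suppose a minimal genus Seifert surface is not unknotted.
Then its complement contains a closed incompressible surface.
This surface is incompressible in $M_J$, and every loop on it has linking number zero with $J$.
A small knot has no such surface.
Nor does a Montesinos, alternating or almost alternating knot, since each closed incompressible surface in its exterior carries a meridian \cite{Oer84,Men84,Ada92}; see also \cite{Oza00}.
Ozawa \cite{Oza02} proved that positive knots have no such surface.
Therefore Theorem \ref{mainthm} applies.
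\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Proof of Lemma \ref{ringlem}}\label{secproofs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We use two facts about an ordered group from \cite{Neu49}.
Given two well-ordered subsets, each element is a product of one element from each in only finitely many ways.
Given a well-ordered set of elements greater than $1$, each element is a product of members of the set in only finitely many ways.
The projections $\Gamma\to\Gamma/\Gamma_k$ are monotone, so the first fact shows that $\D^{(k)}$ is a ring and that $\rho_k$ is a homomorphism.

\begin{proof}
Let $0\neq d\in\D^{(j)}$.
Write $d=qx(1-u)$, where $q\in\Q$, $x$ is the least element of the support of $d$, and $u\in\D^{(j)}$ is supported on elements greater than $1$.
Only finitely many elements of the support of $u$ lie in $\Gamma_j$, so none lies in $\Gamma_k$ when $k$ is large.
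For such $k$, we have $\rho_k(d)\neq0$.
The second fact, applied in $\Gamma/\Gamma_k$, shows that $(1-u)^{-1}=\sum_iu^i$ lies in $\D^{(k)}$.
So $\D$ is a division ring.

Let $C$ be a square matrix over $\Q\Gamma$ with invertible augmentation $\varepsilon(C)$.
Suppose $wC=0$ for a nonzero row $w$ over $\D$.
Choose $k$ with $\rho_k(w)\neq0$, and put $N=\Gamma/\Gamma_k$.
Then $C$ is singular over $\Q((N))$, and hence over its division subring of fractions of the Ore domain $\Q N$.
Clearing denominators gives a nonzero row $w'$ over $\Q N$ with $w'C=0$.

By Jennings' theorem, there is a largest $l$ such that all entries of $w'$ lie in $I_N^l$.
Modulo $I_N^{l+1}$, we have $w'C\equiv w'\varepsilon(C)\not\equiv0$.
This is a contradiction, so $C$ is invertible over $\D$.
\end{proof}

\end{document}
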